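# Universal finite size corrections for a particle in a logarithmically correlated potential, and front relaxation without a KPP equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the free energy $F$ of a particle in a $d$-dimensional Gaussian potential with translation invariant logarithmic correlations of star-scale invariant type, perturbed by short range disorder. Let $t=d\ln L$, where $L$ is the size of the system. We prove that throughout the glass phase, zero temperature included,

$$-\beta_c\,\mathbb EF=2t-\tfrac32\ln t+C_0-\frac{3\sqrt\pi}{\sqrt t}+\tfrac98(5-6\ln2)\frac{\ln t}{t}+\frac{C_1}{t}+O(t^{-7/6}).$$

Only $C_0$ and $C_1$ depend on the model. Earlier results for such fields stop at the constant term. We obtain the corresponding expansion at the glass transition. We also expand the generating function and all cumulants of $F$ to order $1/t$, and show that the law of the minimal energy converges at the exact rate $1/\ln L$. No closed KPP equation is available for this model. We replace it by a linear equation ahead of the front and a contracting coarse graining map across it.

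## I. INTRODUCTION

Much of what is known about glass phases comes from models on trees, and it is a basic question how much of their solution survives in finite dimension. A particle in a logarithmically correlated potential is one of the few systems where the comparison can be made precisely.

Carpentier and Le Doussal [1] argued, by a Coulomb gas renormalization group (RG), that its free energy distribution is governed by the KPP equation, as for the directed polymer on a tree [2]. From Bramson's theorem [3] they deduced a freezing transition, a tail $xe^{-x}$, and a universal correction $\ln\ln L$ to the free energy. Its coefficient is $3/2$ in the glass phase and $1/2$ at the transition. Their KPP equation is an approximation, so it does not determine how far the agreement with the tree extends.

Here we prove that the agreement extends to two more orders. The corrections $(\ln L)^{-1/2}$ and $\ln\ln L/\ln L$ exist and have explicit universal coefficients. At order $1/\ln L$ the shape of the distribution starts to change, and this change is itself frozen. The new terms are sizeable. For $d=1$ and $L=2^{21}$, the largest size considered in [1], $3\sqrt{\pi/t}$ is about $1.4$, while $\frac32\ln t$ is about $4.0$.

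Two lines of earlier work should be compared with this result.

The first established the predictions of [1]. For the fields studied here, convergence in law was proved by Madaule [4] at zero temperature, by Madaule, Rhodes and Vargas [5] in the glass phase, and by Duplantier, Rhodes, Sheffield and Vargas [6] at the transition. There are analogous theorems for the lattice free field and for general covariances [7–9], and exact limit laws on the circle [10]. These results locate the free energy up to $o(1)$. We know of no earlier proof of a vanishing correction, or of a rate of convergence, for a non hierarchical field.

The second concerns the KPP equation itself, and hence branching Brownian motion. The term $3\sqrt{\pi/t}$ was found by Ebert and van Saarloos [11] and proved by Nolen, Roquejoffre and Ryzhik [12]. The term $\ln t/t$ was found by Berestycki, Brunet and Derrida [13] and proved by Graham [14], together with the $1/t$ correction to the profile. The coefficients that we find at the transition have been obtained formally for fronts with a purely exponential tail, by the method of [13] (see [15]). The numbers are therefore not new. What is new is that they govern a translation invariant field, for which there is neither a closed equation nor a branching property.

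We borrow from [11,12,16] the idea that the front acts on the linearized equation as an absorbing wall. The coarse graining of Section III D adapts the stopping lines of Neveu and Chauvin [17]. Lemma 2 is a relative, with exponentially small error, of the tail estimates in [4,5].

Section II defines the model and states the results. Section III derives the RG equations and Section IV solves them. Appendix A contains the tail estimates, and Appendix B two estimates for the heat equation.

## II. MODEL AND RESULTS

### A. The model

Let $d\ge1$. Let $k:\mathbb R^d\to[0,1]$ be smooth and positive definite, with $k(0)=1$ and $k(r)=0$ for $|r|\ge1$. Let $V_L$ be the centered Gaussian field with covariance

$$\mathbb E\,V_L(r)V_L(r')=2\sigma\int_0^{\ln L}k\big(e^{-s}(r-r')\big)\,ds. \tag{1}$$

Its increments have variance $4\sigma\ln|r-r'|+O(1)$ for $1\le|r-r'|\le L$, as in [1].

We add an independent *local disorder* $w$, which may be zero and need not be Gaussian. It is a continuous stationary field whose law does not depend on $L$. We assume that its restrictions to sets at distance at least $1$ are independent, and that $\sup_{Q_0}|w|$ has all exponential moments, where $Q_0=[0,1]^d$.

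The partition function and the free energy are

$$Z=\int_{[0,L]^d}e^{-\beta(V_L(r)+w(r))}\,dr,\qquad F=-\beta^{-1}\ln Z. \tag{2}$$

For $\beta=\infty$, $F$ is the minimum of $V_L+w$ on $[0,L]^d$. We set $t=d\ln L$, $\beta_c=\sqrt{d/\sigma}$ and $b=\beta/\beta_c$, and always assume $1\le b\le\infty$.

Up to a linear change of variable, the generating function of [1,2] is

$$G_t(x)=\mathbb E\exp(-e^{-bx}Z)=\mathbb P(-\beta_cF+\mathcal G/b\le x), \tag{3}$$

where $\mathcal G$ is an independent standard Gumbel variable. The last expression also defines $G_t$ for $b=\infty$.

### B. The known corrections

Put $\gamma=3/2$ if $b>1$ and $\gamma=1/2$ if $b=1$. For $w=0$, the variable $-\beta_cF-2t+\gamma\ln t$ converges in law to a real random variable. This is the result of [4] for $b=\infty$, of [5] for $1<b<\infty$, and of [6] for $b=1$.

We use only the following consequence. For some $C$ and all large $t$,

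$$G_t(2t-\gamma\ln t-C)\le\tfrac12. \tag{4}$$

This remains true with local disorder. Indeed, Jensen's inequality gives $F\le F|_{w=0}+\langle w\rangle$, where $\langle\cdot\rangle$ is the Gibbs average for $w=0$ (evaluation at a minimizer if $\beta=\infty$). By independence and stationarity, $\mathbb E|\langle w\rangle|\le\mathbb E|w(0)|$.

### C. Beyond the constant term

Define $a_1$ and $a_2$ by the following table.

| | $\gamma$ | $a_1$ | $a_2$ |
|---|---|---|---|
| $\beta_c<\beta\le\infty$ | $3/2$ | $3\sqrt\pi$ | $\frac98(5-6\ln2)$ |
| $\beta=\beta_c$ | $1/2$ | $\sqrt\pi/2$ | $\frac14(1-\ln2)$ |

**Theorem.** *There are a continuous distribution function $g$, a function $\psi$ and a number $\theta$, depending only on $d$ and $k$, with the following property. For each $\sigma$, each $\beta\in[\beta_c,\infty]$ and each local disorder $w$, there are constants $c_0,c_1$ such that, with*

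$$m(t)=2t-\gamma\ln t+c_0-\frac{a_1}{\sqrt t}+\frac{a_2\ln t+c_1}{t}, \tag{5}$$

*one has for every $n$, as $t\to\infty$,*

$$\sup_x\,(1+|x|)^n\Big|G_t(m(t)+x)-g(x)-\frac\gamma t\,\psi(x)\Big|=O(t^{-7/6}). \tag{6}$$

*The functions $g-\mathbf 1_{x\ge0}$ and $\psi$ decay faster than any power of $|x|$. As $x\to+\infty$,*

$$1-g(x)=(x+\theta+o(1))\,e^{-x},\qquad \psi(x)\sim\tfrac16x^3e^{-x}. \tag{7}$$

The limit $g$ is necessarily the randomly shifted Gumbel law of [4]. That $\psi$ does not depend on $\beta$ means that freezing persists at order $1/t$. At the transition, the correction to the shape is exactly one third of its value in the glass phase.

**Corollary.** *(i) There are constants $C_0,C_1$ such that*

$$-\beta_c\,\mathbb EF=2t-\gamma\ln t+C_0-\frac{a_1}{\sqrt t}+\frac{a_2\ln t+C_1}{t}+O(t^{-7/6}). \tag{8}$$

*(ii) For $j\ge2$ there are $A_j,B_j$, depending only on $d$ and $k$, such that the $j$-th cumulant of $-\beta_cF$ is*

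$$A_j-(j-1)!\,\zeta(j)\,(\beta_c/\beta)^j+\gamma B_j/t+O(t^{-7/6}). \tag{9}$$

*(iii) For large $t$, the distance $\inf_y\sup_x|G_t(y+x)-g(x)|$ lies between two positive multiples of $1/t$.*

## III. RENORMALIZATION GROUP APPROACH

### A. Idea of the method

Consider the tail $u(t,x)=1-G_t(2t+x)$. Far ahead of the front, it is rare for two regions of the sample to contribute at once. The function $v=e^xu$ therefore obeys the heat equation, with an error exponentially small in $x$. At distance $\ell\sim\ln^2t$ this error is below every power of $1/t$.

We do not look for an equation inside the front. Instead we subdivide the sample, and stop subdividing a region once its effective level is $2\ell$ ahead of the front. This expresses $v$ at $x\le\ell$ as a functional of $v$ near $x=2\ell$. Regions whose level falls to $-\ell$ can be dropped, and this loss makes the functional a strict contraction. Its detailed form is never needed.

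### B. Rescaled variables

Constants $c,C$ may depend on $d,k,\sigma,\beta,w$. Cubes are closed and parallel to the axes.

The fields $X_t(y)=-\beta_cV_L(Ly)$ can be realized together, with

$$\mathbb EX_s(y)X_t(y')=2\int_0^{s\wedge t}k\big(e^{r/d}(y-y')\big)\,dr.$$

Let $\mathcal F_s$ be their filtration, and put $S_t=X_t-2t$.

To treat all temperatures at once, we write the free energy as a maximum. For $b<\infty$, take an independent Poisson process $(r_i,h_i)$ of intensity $dr\,be^{-bh}dh$. Set $\xi(r_i)=h_i-\beta_cw(r_i)$, and $\xi=-\infty$ elsewhere. For $b=\infty$, set $\xi=-\beta_cw$. Define

$$M_t(A,\phi)=\sup_{y\in A}\big[S_t(y)+\xi(e^{t/d}y)+\phi(y)\big],\qquad M_t(A)=M_t(A,0). \tag{10}$$

The formula for Poisson void probabilities gives

$$u(t,x):=\mathbb P(M_t(Q_0)>x)=1-G_t(2t+x),\qquad v(t,x):=e^xu(t,x). \tag{11}$$

We use three properties.

* *Finite range.* The field in (10) with $\phi=0$ is stationary. Its restrictions to sets at distance at least $1$ are independent.
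* *Scaling.* Given $\mathcal F_s$, the family $M_t(A)$ has the law of $M'_{t-s}\big(e^{s/d}A,\,S_s(e^{-s/d}\cdot)\big)$, where $M'$ is an independent copy of $M$.
* *Smoothness.* Let $K_s(y)=e^{-s/d}\sup\{|\nabla X_s(y')|:|y'-y|_\infty\le2e^{-s/d}\}$. For fixed $q$, under the law with density proportional to $e^{qS_s(y)}$, this variable has Gaussian tails uniformly in $s$ and $y$.

For the last property, note that each derivative of positive order of $X_s(e^{-s/d}\cdot)$ has variance bounded in $s$. The change of law adds a deterministic function with bounded gradient. The Sobolev inequality and Gaussian concentration then apply. In particular,

$$\mathbb E\,e^{qS_s(y)+\lambda K_s(y)}\le C_{q,\lambda}\,e^{(q^2-2q)s}. \tag{12}$$

The following estimates are proved in Appendix A.

**Lemma 1.** *There is $p\in(1,2)$ such that, with $\eta_0=(p-1)/(2d+1)$:*

*(a) For every cube $B$, $\mathbb P(M_t(B)>x)\le C(|B|e^{-x}+e^{-px})$. Hence $v$ is bounded.*

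*(b) If $B,B'$ are cubes of side at most $1$ with disjoint interiors, and $x\ge0$, then $\mathbb P(M_t(B)>x,\ M_t(B')>x)\le Ce^{-(1+\eta_0)x}$.*

*(c) For $t\ge1$, $|\partial_xu(t,x)|\le Ce^{-x}$.*

*(d) For large $t$ and $z\ge4\ln t$, $1-u(t,-z)\le Ce^{-z/10}$.*

*(e) Locally uniformly in $t$, $v(t,x)\to v_\infty$ exponentially fast as $x\to+\infty$. Here $v_\infty=0$ if $b>1$, and $v_\infty=\mathbb Ee^{-\beta_cw(0)}$ if $b=1$.*

### C. The linear RG equation ahead of the front

Put $\eta=\eta_0/(2d+1)$.

**Lemma 2.** *Let $t\ge1$ and $\phi\in C^1(\mathbb R^d)$, and write $I(Q)=\int_Qu(t,-\phi(y))\,dy$. For a cube $Q$ with side in $[1,e^2]$,*

$$\big|\mathbb P(M_t(Q,\phi)>0)-I(Q)\big|\le C\big(1+\sup_Q|\nabla\phi|\big)e^{(1+\eta)\sup_Q\phi}. \tag{13}$$

*Let $A$ be a finite union of unit lattice cubes, $Q$ another such cube, and $Q^*$ the union of $Q$ and the lattice cubes touching it. Then, uniformly in $A$,*

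$$\big|\mathbb P(M_t(A\cup Q,\phi)\le0)-e^{-I(Q)}\,\mathbb P(M_t(A,\phi)\le0)\big|\le C\big(1+\sup_Q|\nabla\phi|\big)e^{(1+\eta)\sup_{Q^*}\phi}. \tag{14}$$

*Proof.* Write $E_A=\{M_t(A,\phi)>0\}$.

For (13) we may assume $x:=-\sup_Q\phi\ge0$. Put $N=\lceil e^{\eta x}\rceil$ and $\delta=e^{-(1+\eta)x}$. Tile $Q$ by cubes $B_i$ of side $1/N$, leaving a layer covered by $CN^{d-1}$ such cubes. By Lemma 1(a), this layer contributes $O(\delta)$ to both terms. The Bonferroni inequalities and Lemma 1(b) give

$$\mathbb P(E_Q)=\sum_i\mathbb P(E_{B_i})+O(\delta),$$

because $N^{2d}e^{-(1+\eta_0)x}\le C\delta$.

The same argument for $Q_0$ and a constant function gives, by stationarity,

$$u(t,z)=N^d\,\mathbb P(M_t(B_i)>z)+O(\delta)\qquad(z\ge x).$$

Thus $N^d\mathbb P(E_{B_i})$ lies between $u(t,-\inf_{B_i}\phi)$ and $u(t,-\sup_{B_i}\phi)$, up to $O(\delta)$. So does $N^dI(B_i)$. By Lemma 1(c), these two bounds differ by at most $C\delta\sup_Q|\nabla\phi|$. Summing over $i$ proves (13).

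For (14) we may assume $x:=-\sup_{Q^*}\phi\ge0$. Let $A'$ consist of the cubes of $A$ not touching $Q$. Then $E_Q$ and $E_{A'}$ are independent. By Lemma 1(b) and then 1(a),

$$\mathbb P(E_Q\cap E_A^c)=\mathbb P(E_Q)\mathbb P(E_{A'}^c)+O(e^{-(1+\eta_0)x})=\mathbb P(E_Q)\mathbb P(E_A^c)+O(e^{-(1+\eta_0)x}).$$

Subtract this from $\mathbb P(E_A^c)$, and use (13) and $I(Q)\le Ce^{-x}$. ∎

Apply scaling and (13) to a step $r\in[0,2]$. This gives

$$u(t+r,x)=e^r\,\mathbb E\,u(t,x-S_r(0))+O(e^{-(1+\eta)x}).$$

Under the density $e^{r+S_r(0)}$, the variable $S_r(0)$ is a centered Gaussian of variance $2r$. Hence

$$v(t+r,\cdot)=e^{r\partial_x^2}v(t,\cdot)+O(e^{-\eta x})\qquad(t\ge1,\ 0\le r\le2). \tag{15}$$

It is convenient to smooth $v$. Take a smooth $\chi\ge0$ supported in $(1,2)$ with integral $1$. For $t\ge3$ set

$$U(t,\cdot)=\int\chi(r)\,e^{r\partial_x^2}v(t-r,\cdot)\,dr. \tag{16}$$

Then $U\ge0$, all derivatives of $U$ are bounded, and $U_t-U_{xx}=\int\chi'(r)e^{r\partial_x^2}v(t-r,\cdot)\,dr$. Since $\int\chi'=0$, equation (15) gives

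$$U-v=O(e^{-\eta x}),\qquad U_t-U_{xx}=O(e^{-\eta x}). \tag{17}$$

By interpolation with the bounded higher derivatives, each derivative of $U_t-U_{xx}$ is $O(e^{-\eta x/2})$.

### D. Coarse graining across the front

For large $\ell$, let

$$\mathcal R=[0,\ell^3]\times[2\ell-\ell^{2/3},\,2\ell+\ell^{2/3}],$$

and let $\|\cdot\|$ be the supremum norm on $\mathcal R$. For any function $f(t,x)$, write

$$f_{t,\mu}(s,z)=e^{-\mu}f(t-s,\mu+z).$$

**Proposition 3.** *For each $x\le\ell$ there is a random measure $\nu_x$ on $\mathcal R$, with law depending only on $d,k,\ell,x$, such that $\mathbb E\nu_x(1)\le3/4$ and*

$$v_{t,\mu}(0,x)=\Psi_x(v_{t,\mu})+O(e^{-c\ell}),\qquad \Psi_x(f):=e^x\,\mathbb E\big[1-e^{-e^{-x}\nu_x(f)}\big]. \tag{18}$$

*The error is uniform in $x\le\ell$, $t\ge\ell^3+1$ and $|\mu|\le\ell^{2/3}$.*

*Proof.* For $x\le-\ell$ take $\nu_x=0$. Assume now $-\ell<x\le\ell$.

*Construction.* Put $h=d\ln2$, $j_*=\lfloor\ell^3/h\rfloor$ and $R_j(y)=x-S_{jh}(y)$. Starting from $Q_0$, examine dyadic cubes as follows. A cube $Q$ of side $2^{-j}$ and center $y_Q$ is *stopped* if $R_j(y_Q)\ge2\ell$. Otherwise it is *discarded* if $R_j(y_Q)\le-\ell$ or $j=j_*$. In the remaining case its $2^d$ children are examined. Define

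$$\nu_x(f)=\sum_{Q\ \rm stopped}\int_Qe^{jh+S_{jh}(y)}\,(f\mathbf 1_{\mathcal R})(jh,R_j(y))\,dy,$$

where $j$ is the generation of $Q$.

Let $\mathbb P^y$ have density $e^{s+S_s(y)}$ on $\mathcal F_s$. Under it, $R_j(y)$ is a centered Gaussian random walk started at $x$, and a martingale for $\mathcal F_{jh}$. For $\mathcal F_{jh}$-measurable variables $\epsilon_Q\ge0$ indexed by the cubes of generation $j$,

$$e^x\,\mathbb E\sum_Q\epsilon_Q=\int_{Q_0}\mathbb E^y\big[e^{R_j(y)}\epsilon_{Q(y)}\big]\,dy, \tag{19}$$

where $Q(y)$ is the cube containing $y$.

*Mass of $\nu_x$.* Let $\tau$ be the generation at which the cube containing $y$ is stopped or discarded. Put

$$\Omega=\max_{1\le j\le j_*}|R_j(y)-R_{j-1}(y)|+\sqrt d\,\max_{j\le j_*}K_{jh}(y).$$

The Gaussian tails give $\mathbb E^y\Omega=o(\ell)$ and $\mathbb P^y(\Omega>\ell^{2/3})\le Ce^{-c\ell^{4/3}}$.

For $j\le\tau$ we have $-\ell-\Omega\le R_j(y)\le2\ell+\Omega$. If $y$ is stopped, then also $R_\tau(y)\ge2\ell-\Omega$. Optional stopping gives

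$$\ell\ge x\ge-\ell+3\ell\,\mathbb P^y(y\text{ is stopped})-\mathbb E^y\Omega.$$

Therefore $\mathbb E\nu_x(1)\le\int_{Q_0}\mathbb P^y(y\text{ is stopped})\,dy\le\frac23+o(1)$.

In each block of $\lceil\ell^2\rceil$ steps, the walk moves by more than $5\ell$ with probability bounded below. Hence also $\mathbb P^y(\tau=j_*)\le Ce^{-c\ell}$.

*Removing the cubes.* Let $A_j$ be the union of the examined cubes of generation $j$. Let $\Lambda_j$ be the sum, over stopped cubes $Q$ of generations $i<j$, of

$$e^{ih}\int_Qu(t-ih,\mu+R_i(y))\,dy.$$

Set

$$\Phi_j=\mathbb E\big[e^{-\Lambda_j}\,\mathbf 1\{M_t(A_j)\le\mu+x\}\big].$$

Then $\Phi_0=1-u(t,\mu+x)$ and $\Phi_{j_*+1}=\mathbb Ee^{-\Lambda_{j_*+1}}$.

Condition on $\mathcal F_{jh}$, which determines $A_j,A_{j+1},\Lambda_j,\Lambda_{j+1}$. After scaling, the cubes of generation $j$ are unit lattice cubes, and $\phi=-\mu-R_j(2^{-j}\cdot)$. Remove the stopped cubes one at a time by (14), and the discarded cubes by a union bound. This gives $|\Phi_j-\Phi_{j+1}|\le\mathbb E\sum_Q\epsilon_Q$. For $y\in Q$ and $K=K_{jh}(y)$, the errors satisfy

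$$e^{R_j(y)}\epsilon_Q\le Ce^{CK+2|\mu|}\times\begin{cases}e^{-2\eta\ell}&\text{if $Q$ is stopped},\\ e^{-\ell}&\text{if $Q$ is discarded and $j<j_*$},\\ 1&\text{if $Q$ is discarded and $j=j_*$}.\end{cases}$$

The second line uses $\epsilon_Q\le1$, and the third uses the boundedness of $v$.

Now use (19), with Cauchy–Schwarz and the bound on $\mathbb P^y(\tau=j_*)$ in the third case. Summing over $j$ gives

$$e^x|\Phi_0-\Phi_{j_*+1}|\le Ce^{-c\ell}.$$

Finally, $\Lambda_{j_*+1}-e^{-x}\nu_x(v_{t,\mu})$ is nonnegative, and comes only from points where $\Omega>\ell^{2/3}$. Its expectation is at most $Ce^{-x+|\mu|-c\ell^{4/3}}$. This proves (18). ∎

We record the properties of $\Psi_x$ that will be used. First, $\Psi_x(0)=0$, and for $f_1,f_2\ge0$,

$$|\Psi_x(f_1)-\Psi_x(f_2)|\le\tfrac34\|f_1-f_2\|. \tag{20}$$

Next suppose $\sum\lambda_i=0$, $f_1>0$, and $|f_i-f_1|\le\epsilon f_1$ with $\epsilon\le1/2$. Then

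$$\Big|\sum\lambda_i\Psi_x(f_i)\Big|\le\tfrac34\Big\|\sum\lambda_if_i\Big\|+\epsilon^2\|f_1\|\sum|\lambda_i|, \tag{21}$$

$$e^{-x}\Big|\sum\lambda_i\Psi_x(f_i)\Big|\le\Big\|\sum\lambda_if_i/f_1\Big\|+2\epsilon^2\sum|\lambda_i|. \tag{22}$$

To see this, expand the exponential to first order around $\Lambda=e^{-x}\nu_x(f_1)$. The constant terms cancel. The linear terms give the first bounds, using $e^{-\Lambda}\le1$ and $\Lambda e^{-\Lambda}\le1$ respectively. Each remainder is at most $\frac12\epsilon^2\Lambda^2e^{-\Lambda/2}\le\epsilon^2\min(\Lambda,2)$.

## IV. ANALYSIS OF THE RG EQUATIONS

### A. Two linear estimates

We write $f\prec f'$, or $f=O_\prec(f')$, if $|f|\le C_\varepsilon t^\varepsilon f'$ for every $\varepsilon>0$ and large $t$. A quantity is *negligible* if it is $O(t^{-n})$ for all $n$.

The *outer region* is $x\ge c\ln^2t$, and the *strip* is $c\ln^2t\le x\le C\ln^2t$. An estimate in either region is meant to hold uniformly there, for every fixed $0<c<C$.

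In applying Proposition 3, all times will be comparable to a large $T$. The length $\ell$ will be a fixed multiple of $\ln^2T$, and $\mu=O(\ln T)$. By (17) and (20), we may then replace $v$ by $U$ on the right of (18). At $x=\ell$ we may also do so on the left:

$$U_{t,\mu}(0,\ell)=\Psi_\ell(U_{t,\mu})+\text{negligible}. \tag{23}$$

Call $W$ *almost caloric* if it is smooth on some $[t_0,\infty)\times[0,\infty)$, it and all its derivatives are bounded, and $W_t-W_{xx}$ and all its derivatives are $O(e^{-\eta x/2})$. The function $U$ and its derivatives are examples. On a parabolic cylinder of radius $r\in[1,\sqrt t/2]$ in the outer region, the usual interior estimates give

$$|\partial_t^j\partial_x^iW(t,x)|\le Cr^{-2j-i}\sup_{(t-r^2,t]\times(x-r,x+r)}|W|+\text{negligible}. \tag{24}$$

The next two lemmas are proved in Appendix B. The first says that a contraction acts as an absorbing wall.

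**Lemma 4.** *Let $a\ge0$, and let $W$ be almost caloric with $W\prec t^{-a}$ for $x\ge\sqrt t/\ln t$. Suppose that for each fixed $c>0$, with $\ell=c\ln^2T$ and $T/2\le t\le T$,*

$$|W(t,\ell)|\le\tfrac34\|W_{t,0}\|+O_\prec(t^{-a-1/2}).$$

*Then $W\prec xt^{-a-1/2}$ in the outer region.*

Let $D(t,x)=xe^{-x^2/4t}/(2\sqrt\pi\,t^{3/2})$.

**Lemma 5.** *Let $0<a\le5/2$. Let $W$ be almost caloric and exponentially decaying in $x$ at each fixed time. If $W\prec t^{-a}$ in the strip, there are constants $d_1,d_2$ such that, in the outer region,*

$$W=d_1D+d_2D_t+O_\prec(t^{-a}).$$

### B. Leading order and regularity

Put $H_0=2\sqrt\pi D$ if $b>1$, and $H_0=\sqrt\pi\,\mathrm{erf}(x/(2\sqrt t))$ if $b=1$. This is an odd solution of the heat equation, with slope $t^{-\gamma}$ at $x=0$. We claim that for some $\kappa>0$, in the outer region,

$$U=\kappa H_0+O_\prec(t^{-\gamma}), \tag{25}$$

$$\partial_t^jU\prec xt^{-\gamma-j}\qquad(j=1,2). \tag{26}$$

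*Proof of (25).* By (23) and (20) with $f_2=0$, Lemma 4 applies to $U$. Thus $U\prec t^{-a}$ in the outer region implies $U\prec t^{-a-1/2}$ in the strip. We start from $a=0$.

If $b=1$, take $\kappa=v_\infty/\sqrt\pi$. By Lemma 1(e), Lemma 5 applies to $U-\kappa H_0$ with exponent $1/2$. This gives (25).

If $b>1$, apply Lemmas 4 and 5 to $U$ alternately. We obtain $U\prec t^{-1/2}$, then $U\prec t^{-1}$, and then (25) with some $\kappa$. Since $U\ge0$, we have $\kappa\ge0$.

Suppose $\kappa=0$. Lemma 4 then gives $U\prec t^{-2}$ in the strip, and (18) gives $v(t,x)\prec t^{-2}$ for all $x\le0$. But (4) says that $v(t,-\frac32\ln t-C)\ge ct^{-3/2}$. Hence $\kappa>0$.

*Proof of (26).* By (25) and (24), $\partial_t^jU\prec t^{1/2-\gamma-j}$ for $x\ge\sqrt t/\ln t$. It remains to check the boundary inequality of Lemma 4, with error $t^{-\gamma-j}$. Put $\delta=T^{-10}$.

For $j=1$, subtract (23) at times $t+\delta$ and $t$, with $\mu=0$. Use (20) and divide by $\delta$. Since $U_{tt}$ is bounded, the inequality holds for $U_t$ with error $O(\delta)$.

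Before treating $j=2$ we need a lower bound on $U$. The case $j=1$ shows that $\partial_x^2(U-\kappa H_0)\prec xt^{-\gamma-1}$. Interpolating with (25) on an interval of length $t^{1/3}$ gives $U_x=\kappa t^{-\gamma}(1+o(1))$ in the strip. Integrating from $x/2$ to $x$ and using $U\ge0$, we find $U\ge t^{-\gamma}$ in the strip for large $t$.

Now apply (21) to $U_{t,0}$, $U_{t+\delta,0}$ and $U_{t+2\delta,0}$, with coefficients $(1,-2,1)/\delta^2$. We may take $\epsilon\prec\delta/t$, and $\|U_{t,0}\|\prec t^{-\gamma}$. The inequality for $U_{tt}$ follows, with error $O_\prec(t^{-\gamma-2})$. ∎

### C. The explicit front

The universal coefficients come from a solution of the heat equation which nearly vanishes at a moving point $\mu_*(t)$ and has slope $e^{\mu_*(t)}$ there. This is the free boundary problem analyzed in [13]. We need only an approximate solution. Put

$$\mu_*(t)=-\gamma\ln t-\frac{a_1}{\sqrt t}+\frac{a_2\ln t-a_1^2/2}{t},\qquad \Pi(s,z)=\frac{z^2}2-\frac{z^3}6-s(1-z).$$

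**Lemma 6.** *There is a solution $H$ of the heat equation on $t>0$, $x\in\mathbb R$, with the following properties. The difference $H-H_0$ decays exponentially as $x\to+\infty$, and $\partial_x^j(H-H_0)\prec t^{-\gamma-j/2}$ for $x\ge-\sqrt t$ and all $j\ge0$. Moreover, for $s,z\prec1$,*

$$H_{t,\mu_*(t)}(s,z)=z+\omega_*(t)+\frac\gamma t\,\Pi(s,z)+O_\prec(t^{-3/2}),\qquad \omega_*(t)\prec\frac1t. \tag{27}$$

*Proof.* Let

$$\mathcal H_a(t,x)=\frac1{2\pi i}\int e^{\zeta t-x\sqrt\zeta}\,\zeta^{a-1}\,d\zeta.$$

The contour is oriented upward. It consists of the rays $\arg\zeta=\pm3\pi/4$, $|\zeta|\ge1$, joined by the arc of the unit circle through $1$.

This function solves the heat equation, is entire in $a$, and equals $t^{-a}\mathcal H_a(1,x/\sqrt t)$. It decays exponentially as $x\to+\infty$, with all its derivatives in $x$ and $a$. Hankel's formula gives

$$\mathcal H_a(t,0)=\frac{t^{-a}}{\Gamma(1-a)},\qquad \partial_x\mathcal H_a(t,0)=-\frac{t^{-a-1/2}}{\Gamma(\frac12-a)}.$$

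Define

$$N(\epsilon)=-\frac{\Gamma(1-\gamma-\epsilon)}{\Gamma(\frac12-\gamma-\epsilon)}=N_1(\epsilon+n\epsilon^2+\cdots).$$

For $\gamma=1/2$ this is $\epsilon\,\Gamma(\frac12-\epsilon)/\Gamma(1-\epsilon)$, so $(N_1,n)=(\sqrt\pi,\,2\ln2)$. For $\gamma=3/2$ it is multiplied by $(1+\epsilon)/(\frac12+\epsilon)$, so $(N_1,n)=(2\sqrt\pi,\,2\ln2-1)$. The table of Section II therefore reads

$$a_1=\gamma N_1,\qquad a_2=\gamma^2(1-\gamma n). \tag{28}$$

Call $t^\gamma\big(f(t,0),f_x(t,0)\big)$ the *data* of $f$. The data of $H_0$ are $(0,1)$. The two families $\Gamma(1-\gamma-\epsilon)\mathcal H_{\gamma+\epsilon}$ and $-\Gamma(-\gamma-\epsilon)\mathcal H_{\gamma+1/2+\epsilon}$ have data

$$t^{-\epsilon}\Big(1,\ \frac{N(\epsilon)}{\sqrt t}\Big)\qquad\text{and}\qquad t^{-\epsilon}\Big(-\frac{N(\epsilon)}{(\gamma+\epsilon)\sqrt t},\ \frac1t\Big).$$

Let $-H_1$ be the coefficient of $\epsilon$ in the first family. Let $-H_2$ and $H_3$ be the coefficients of $\epsilon$ and $\epsilon^2$ in the second. With $\lambda=\ln t$, the data of $H_1,H_2,H_3$ are

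$$\Big(\lambda,\ -\frac{a_1}{\gamma\sqrt t}\Big),\qquad\Big(\frac{a_1}{\gamma^2\sqrt t},\ \frac\lambda t\Big),\qquad\Big(\frac{a_1(\lambda-n+1/\gamma)}{\gamma^2\sqrt t},\ \frac{\lambda^2}{2t}\Big).$$

Set

$$H=H_0+\gamma H_1+(a_2+\gamma^2)H_2-\gamma^3H_3.$$

The bounds on $H-H_0$ follow from scaling. By (28),

$$t^\gamma H(t,0)=\gamma\lambda+\frac{a_1(1-\gamma\lambda)}{\sqrt t},\qquad t^\gamma H_x(t,0)=1-\frac{a_1}{\sqrt t}+\frac{(a_2+\gamma^2)\lambda-\gamma^3\lambda^2/2}{t}.$$

Differentiating in time gives, up to $O_\prec(t^{-3/2})$,

$$t^\gamma H_{xx}(t,0)=\frac{\gamma-\gamma^2\lambda}{t},\qquad t^\gamma H_{xxx}(t,0)=-\frac\gamma t.$$

Also $t^\gamma\partial_x^4H\prec t^{-2}$ for $x\prec1$.

Taylor's formula at $x=\mu_*(t)$ now gives $t^\gamma H\prec1/t$. At the same point, up to $O_\prec(t^{-3/2})$,

$$t^\gamma H_x=1-\frac{a_1}{\sqrt t}+\frac{a_2\lambda}t=t^\gamma e^{\mu_*},\qquad t^\gamma H_{xx}=\frac\gamma t,\qquad t^\gamma H_{xxx}=-\frac\gamma t.$$

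These relations prove (27) for $s=0$. The general case follows from $H(t-s,x)=H-sH_{xx}+O_\prec(t^{-\gamma-2})$. ∎

### D. Matching

For constants $t_1,x_1$, put $H^*(t,x)=\kappa H(t+t_1,x-x_1)$ and $W=U-H^*$. We prove the following statement for $\alpha=0,\frac15,\frac25,\frac35,\frac45,1$ in turn.

$(\mathrm I_\alpha)$ *For some $t_1,x_1$, one has $W\prec t^{-\gamma-\alpha}$ in the outer region.*

By (25) and Lemma 6, $(\mathrm I_0)$ holds for every choice of $t_1,x_1$.

Assume $(\mathrm I_\alpha)$ with $\alpha\le1$. By (26) and Lemma 6, $\partial_x^4W\prec xt^{-\gamma-2}$. Use the elementary inequality

$$|\partial_x^jW(x)|\le C\Big(R^{-j}\sup_{[x,x+R]}|W|+R^{4-j}\sup_{[x,x+R]}|\partial_x^4W|\Big),\qquad j=1,2,$$

with $R=t^{1/5}$. In the strip it gives $W_x\prec t^{-\gamma-\alpha-1/5}$ and $W_{xx},W_t\prec t^{-\gamma-\alpha-2/5}$. Thus $W$ is constant up to $O_\prec(t^{-\gamma-\alpha-1/5})$ across the strip, over time intervals of length $O(\ln^6t)$.

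Set

$$\mu(t)=\mu_*(t)+\ln\kappa-\gamma t_1/t,\qquad \theta=\ln\kappa-x_1,\qquad f^{(t)}=U_{t,\mu(t)}.$$

Note that $\mu(t)=\mu_*(t+t_1)+\ln\kappa+O(t^{-3/2})$. By (27), for $z$ in the strip and $0\le s\le C\ln^6t$,

$$f^{(t)}(s,z)=z+\theta+\omega(t)+\frac\gamma t\,\Pi(s,z+\theta)+O_\prec(t^{-\alpha-1/5}), \tag{29}$$

where

$$\omega(t)=\omega_*(t+t_1)+e^{-\mu(t)}W(t,\ln^2t)\prec t^{-\alpha}.$$

The only unknown function of time in (29) is the additive constant $\omega(t)$. The contraction will control it.

Suppose $\alpha\le4/5$. For $t,t'\in[T,2T]$, equations (23), (20) and (29) give

$$|\omega(t)-\omega(t')|\le\tfrac34|\omega(t)-\omega(t')|+O_\prec(T^{-\alpha-1/5}).$$

Summing over dyadic $T$, we find $\omega(t)=\omega_\infty+O_\prec(t^{-\alpha-1/5})$ for some $\omega_\infty$. Hence $e^{-\mu}W=\omega_\infty+O_\prec(t^{-\alpha-1/5})$ in the strip.

Replace $x_1$ by $x_1-\omega_\infty$. By (27), this adds $\omega_\infty+O_\prec(1/t)$ to $e^{-\mu}H^*$ in the strip. The new $W$ is therefore $O_\prec(t^{-\gamma-\alpha-1/5})$ there. Lemma 5 gives

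$$W=d_1D+d_2D_t+O_\prec(t^{-\gamma-\alpha-1/5}).$$

If $b>1$, then $d_1=0$ by $(\mathrm I_0)$. If $b=1$, the term $D_t=O(t^{-2})$ is part of the error, and $D$ is a multiple of $\partial_tH_0$. In both cases the remaining term can be written $\kappa t_2\,\partial_tH_0$.

Replacing $t_1$ by $t_1+t_2$ adds $\kappa t_2\,\partial_tH_0+O_\prec(t^{-\gamma-1})$ to $H^*$. This proves $(\mathrm I_{\alpha+1/5})$.

From now on $t_1,x_1$ are given by $(\mathrm I_1)$. Then (29) holds with error $O_\prec(t^{-6/5})$ and with $\omega\prec1/t$. We put $m(t)=2t+\mu(t)$, which has the form (5).

### E. The distribution of the free energy

*Proof of the Theorem.* Fix $d$ and $k$, and call a choice of $(\sigma,\beta,w)$ a model. Take $\ell=\ln^2T$. The maps $\Psi_x$ are the same for all models. Comparing two models at time $T$ by (20), (23) and (29) gives $|\theta-\theta'|\le\frac34|\theta-\theta'|+o(1)$. Thus $\theta$ does not depend on the model.

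Take three models, possibly equal, times $T_i\in[T,4T]$, and numbers $|\lambda_i|\le2$ with

$$\sum\lambda_i=0,\qquad\sum\lambda_i\gamma_i/T_i=0. \tag{30}$$

Let $f_i$ and $\omega_i$ be the corresponding $f^{(T_i)}$ and $\omega(T_i)$. By (29), on $\mathcal R$ and at $(0,\ell)$,

$$\sum\lambda_if_i=\sum\lambda_i\omega_i+O_\prec(T^{-6/5}).$$

On $\mathcal R$ we also have $1\le f_1\prec1$ and $f_i-f_1\prec1/T$. Hence (21) and (23) give

$$\Big|\sum\lambda_i\omega_i\Big|\le\tfrac34\Big|\sum\lambda_i\omega_i\Big|+O_\prec(T^{-6/5}).$$

It follows that $\sum\lambda_i\omega_i$ and $\|\sum\lambda_if_i\|$ are both $O_\prec(T^{-6/5})$.

Let $q_t(x)=1-G_t(m(t)+x)=e^{-x}v_{t,\mu(t)}(0,x)$, evaluated at $T_i$ in the $i$-th model. By (18), (21) and (22),

$$(1+e^x)\Big|\sum\lambda_iq_{T_i}(x)\Big|\prec T^{-6/5}\qquad(-\ell^{2/3}\le x\le\ell). \tag{31}$$

Outside this interval, $(1+|x|)^n|q_{T_i}(x)-\mathbf 1_{x<0}|$ is negligible, by Lemma 1(a) and (d).

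We now extrapolate, first within a single model. Let $Y(t)$ take values in a Banach space. Suppose that $\sum\lambda_iY(T_i)$ has norm at most $CT^{-7/6}$ whenever $T\ge T_0$ and (30) holds. Let $Y_T^0+\gamma Y_T^1/t$ be the function that agrees with $Y$ at $t=T$ and $t=2T$. By hypothesis it differs from $Y$ by $O(T^{-7/6})$ on $[T,4T]$. Therefore

$$Y^0_{2T}-Y^0_T=O(T^{-7/6}),\qquad Y^1_{2T}-Y^1_T=O(T^{-1/6}).$$

Summing over $T=2^jT_0$ gives

$$Y(t)=Y^0+\gamma Y^1/t+O(t^{-7/6})\qquad(t\ge T_0), \tag{32}$$

with a constant depending only on $C$.

Apply this to $q_t-\mathbf 1_{x<0}$, in the norm $\sup_x(1+|x|)^n|\cdot|$. This proves (6) and the stated decay. The function $g$ is a uniform limit of continuous distribution functions, so it is one itself. To compare two models, take $\lambda=(1,-1,0)$ and $\gamma_1/T_1=\gamma_2/T_2$ in (31). This shows that $g$ and $\psi$ are the same for both.

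It remains to prove (7). Applied to $\omega$, equation (32) gives $\omega(t)=\gamma\bar\omega/t+O(t^{-7/6})$ for some $\bar\omega$. For large $x$, put $T_0=e^{\sqrt x}$. By (31), equation (32) applies to $Y(t)=e^xq_t(x)$ with a constant independent of $x$. Compare it with (29) at $t=T_0$ and $t=2T_0$. Solving the two linear equations gives

$$e^x(1-g(x))=x+\theta+O(T_0^{-7/6}),\qquad -e^x\psi(x)=\bar\omega+\Pi(0,x+\theta)+O(T_0^{-1/6}).$$

This implies (7). ∎

*Proof of the Corollary.* By (6), each moment of $-\beta_cF+\mathcal G/b-m(t)$ has the form $A+\gamma B/t+O(t^{-7/6})$, with $A,B$ depending only on $d$ and $k$. So does each cumulant. Subtracting the cumulants of $\mathcal G/b$ proves (i) and (ii).

The upper bound in (iii) follows from (6). If the lower bound failed, there would be shifts $\delta_t\to0$ such that, along a sequence, $t[g(\cdot+\delta_t)-g]\to\gamma\psi$ uniformly. Integrating over bounded intervals shows that $t\delta_t$ converges, and that $\int_x^\infty\psi$ is a constant multiple of $1-g(x)$. This contradicts (7). ∎

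## V. CONCLUSION

The correspondence with KPP fronts proposed in [1] gives the mean free energy correctly through order $\ln\ln L/\ln L$, up to an additive constant. For the fields (1) this holds in every dimension, at every temperature up to and including the transition, and in the presence of non Gaussian local disorder. The geometry of the field enters the non linear region only through the map $\Psi_x$. The explicit coefficients do not depend on the form of this map, which is the reason for their universality.

Several questions remain open. The proof uses the exact scaling of (1), so it does not cover the lattice free field or the periodic chain simulated in [1]. The constants $c_0,c_1$ are not computed, and the estimates are not uniform as $\beta\downarrow\beta_c$. We do not expect the exponent $7/6$ to be optimal.

## APPENDIX A: TAIL ESTIMATES

We prove Lemma 1. A *cell* is a cube of side $e^{-t/d}$. If $b>1$, fix $p\in(1,\min(b,2))$. If $b=1$, take $p=3/2$ and put

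$$\mathcal Z(B)=e^t\int_Be^{S_t(y)-\beta_cw(e^{t/d}y)}\,dy.$$

In that case, given $X$ and $w$, the event $\{M_t(B)>x\}$ has probability $1-\exp(-e^{-x}\mathcal Z(B))$. These events are conditionally independent for disjoint cubes.

*(a) and (e).* For $b=1$, use $\mathbb E\mathcal Z(B)=v_\infty|B|$ and $z-z^2/2\le1-e^{-z}\le z$.

For $b>1$, the largest Poisson mark in a unit cube exceeds $h$ with probability at most $e^{-bh}$. By (12), a cell $B$ therefore satisfies

$$\mathbb P(M_t(B)>x)\le Ce^{(q^2-2q)t-qx},\qquad q\in\{1,p\}.$$

For a cube smaller than a cell, take $q=p$. Cover a larger cube by $2^d|B|e^t$ cells and take $q=1$. Covering $Q_0$ and taking $q=p$ gives (e).

*(b).* First let both cubes have side $r\le1$ and be at distance at least $r$. We show that the probability is at most $Ce^{-px}$. Put $s=d\ln(1/r)$.

* If $b=1$, the covariance of $X_t$ between the cubes is at most $2s$. Hence $\mathbb E\mathcal Z(B)\mathcal Z(B')\le Cr^{2d}e^{2s}=C$, and the probability is at most $Ce^{-2x}$.
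* If $b>1$ and $s>t$, then $B$ lies in a cell, and the bound above with $q=p$ suffices.
* If $b>1$ and $s\le t$, the two events are independent given $\mathcal F_s$. Their conditional probabilities are at most $Ce^{\sup_BS_s-x}$ and $Ce^{\sup_{B'}S_s-x}$. Cauchy–Schwarz and (12) with $q=2$ give the bound $Ce^{-2x}$.

In general, a hyperplane orthogonal to an axis separates the interiors of $B$ and $B'$. Cover the part of $B$ within distance $r$ of it by $Cr^{1-d}$ cubes of side $r$, and use (a). Cover the rest of $B$, and $B'$, by two families of $Cr^{-d}$ such cubes at distance at least $r$ from each other. The probability is then at most $C(re^{-x}+r^{-2d}e^{-px})$. Take $r=e^{-\eta_0x}$.

*(c).* The covariance of $\int_{[-1,2]^d}X_1$ with $X_t(y)$ is the same positive number for all $y\in Q_0$ and $t\ge1$. Gaussian regression therefore gives $M_t(Q_0)=\mathcal N+\tilde M$. Here $\mathcal N$ is a centered Gaussian of fixed positive variance, independent of $\tilde M$. Since $\mathbb P(\tilde M>z)\le2u(t,z)\le Ce^{-z}$,

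$$|\partial_xu|\le C\,\mathbb E\big[|\mathcal N|\,\mathbf 1\{\tilde M>x-\mathcal N\}\big]\le Ce^{-x}.$$

*(d).* First let $z\ge5t$. Restricting the supremum to one cell, and using (12) with $q=-1$, gives $\mathbb Ee^{-M_t(Q_0)}\le Ce^{3t}$. Markov's inequality then suffices.

Now let $4\ln t\le z\le5t$, and put $s=z/10\le t/2$. By (12) and a union bound,

$$\mathbb P\big(\inf_{Q_0}S_s<-z/2\big)\le Ce^{4s-z/2}=Ce^{-z/10}.$$

Choose at least $ce^s$ cubes of side $e^{-s/d}$ in $Q_0$, at mutual distance at least $e^{-s/d}$. Given $\mathcal F_s$, their maxima are independent. Outside the event above, each exceeds $-z/2-2\ln t\ge-z$ with conditional probability at least $1/2$, by (4). Hence $1-u(t,-z)\le Ce^{-z/10}+2^{-ce^s}$. ∎

## APPENDIX B: THE HEAT EQUATION WITH AN APPROXIMATE WALL

*Proof of Lemma 4.* Put $\rho=\sqrt T/\ln T$ and $\delta=T^{-a-1/2+\varepsilon}$. On $[T/3,T]\times[\ell,\rho]$, consider

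$$\bar W=\delta(x+3\ell)+T^{-a-2}t+Te^{-(t-T/2)/\rho^2}\sin\frac{x+3\ell}\rho.$$

For large $T$ we have $|W|<\bar W$ when $t\le T/2$, because of the third term. The same holds at $x=\rho$, because of the first.

Suppose that $|W|=\bar W$ somewhere, and consider the first time $t$ at which this happens. It cannot happen at an interior $x$, since $\bar W_t-\bar W_{xx}=T^{-a-2}>|W_t-W_{xx}|$.

It cannot happen at $x=\ell$ either. For $(s,z)\in\mathcal R$ we have $(z+3\ell)/(4\ell)\le\frac54+o(1)$ and $e^{s/\rho^2}=1+o(1)$. Concavity of the sine then gives $\bar W(t-s,z)\le1.3\,\bar W(t,\ell)$. Hence

$$|W(t,\ell)|\le0.975\,\bar W(t,\ell)+o(\delta)<\bar W(t,\ell).$$

Thus $|W(T,x)|\le\bar W(T,x)\le5\delta x$ on $[\ell,\rho]$. For $x\ge\rho$ the conclusion follows directly from the hypothesis. ∎

*Proof of Lemma 5.* Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\tilde W=\vartheta(x/\ln^2t)\,W$. In the outer region $\tilde W-W\prec t^{-a}$, so it suffices to expand $\tilde W$.

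By (24), $W_x\prec t^{-a}$ in the strip. The source $f=\tilde W_t-\tilde W_{xx}$ therefore satisfies $\sup_x(1+x)^7|f(t,x)|\prec t^{-a}$. Since $\tilde W$ is bounded and vanishes at $x=0$,

$$\tilde W(t,x)=\int_0^\infty P_{t-t_0}(x,y)\tilde W(t_0,y)\,dy+\int_{t_0}^t\!\int_0^\infty P_{t-s}(x,y)f(s,y)\,dy\,ds.$$

Here $P_r(x,y)=\frac12\int_{-y}^yD(r,x+z)\,dz$ is the Dirichlet heat kernel of the half line. Note that $\partial_x^nD(r,\cdot)=O(r^{-1-n/2})$.

The kernel has mass at most $1$ and is at most $Cy/r$. The times $s\ge t/2$ thus contribute

$$O_\prec\Big(t^{-a}\int_0^t\frac{dr}{1+r}\Big)=O_\prec(t^{-a}).$$

For $s\le t/2$, let $j\in\{0,1,2\}$ satisfy $j<a\le j+1$. By Taylor's formula, $P_{t-s}(x,y)$ equals the first $j$ terms of

$$yD(t,x)+\big(y^3/6-sy\big)D_t(t,x),$$

up to $O\big((1+y)^5s^jt^{-1-j}\big)$, uniformly in $x$. This remainder contributes $O_\prec\big(t^{-1-j}\int_{t_0}^ts^{j-a}ds\big)=O_\prec(t^{-a})$.

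For $i<j$, the coefficient of $\partial_t^iD$ is an integral over $s\le t/2$. It converges as $t\to\infty$, with a tail $O_\prec(t^{i+1-a})$. Since $\partial_t^iD=O(t^{-1-i})$, replacing this coefficient by its limit costs $O_\prec(t^{-a})$. The initial datum is expanded in the same way. ∎
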